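\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hw}{e^{-it\sqrt{-\Delta}}}

\begin{document}

\title[An elementary proof of a local smoothing estimate]
{An elementary proof of the Gao--Liu--Miao--Xi local smoothing estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B20; Secondary: 35L05}
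\keywords{Local smoothing; wave equation; multilinear restriction; Lipschitz graph}

\begin{abstract}
We give a short, self-contained proof of the local smoothing estimate of Gao, Liu, Miao and Xi for the half-wave operator in dimensions $n\ge3$. The proof covers a level set by Lipschitz graphs and then applies a $TT^*$ argument. It needs no polynomial partitioning, no decoupling theorem and no Monge--Amp\`ere equation. Along the way we obtain the $k$-linear restriction estimate for the cone at the conjectured exponent, with an arbitrarily small power loss.
\end{abstract}

\maketitle

\section{Introduction}

The solution of the Cauchy problem
\[
(\partial_t^2-\Delta)u=0\ \text{ on }\R^n\times\R,\qquad u(\cdot,0)=f,\quad \partial_tu(\cdot,0)=0
\]
is the mean of the two half-waves $e^{\pm it\sqrt{-\Delta}}f$. Peral \cite{Peral} and Miyachi \cite{Miy} showed that at a fixed time a half-wave loses
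\[
s_p:=(n-1)\Big|\frac12-\frac1p\Big|
\]
derivatives in $L^p$. Sogge \cite{Sogge} found that integration in time wins some of them back, and he predicted how many.

\begin{conjecture}\label{conj}
Let $n\ge2$ and $2<p<\infty$. For every $\sigma<\min\{1/p,s_p\}$,
\begin{equation}\label{LS}
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^n\times[1,2])}\le C\|f\|_{L^p_{s_p-\sigma}(\R^n)}.
\end{equation}
\end{conjecture}

Wolff \cite{Wolff00} introduced decoupling in order to treat large $p$, and the decoupling theorem of Bourgain and Demeter \cite{BD} gave the conjecture for $p\ge\frac{2(n+1)}{n-1}$. Guth, Wang and Zhang \cite{GWZ} settled the case $n=2$. For $n\ge3$ and smaller $p$, Gao, Liu, Miao and Xi improved on the decoupling bound with the following theorem; see also the independent work of Beltran and Saari \cite{BS}. Our aim is to prove it by elementary means.

\begin{theorem}[{\cite[Theorem 1.2]{GLMX}}]\label{main}
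Let $n\ge3$ and
\[
p_n:=\begin{cases}2\,\frac{3n+5}{3n+1},& n\text{ odd},\\[3pt] 2\,\frac{3n+6}{3n+2},& n\text{ even}.\end{cases}
\]
If $p_n<p<\infty$, then \eqref{LS} holds for every $\sigma<\frac2p-\frac12$.
\end{theorem}

Let us review the existing proofs. The original one establishes a $k$-broad estimate for a class of cones by polynomial partitioning, following Guth \cite{Guth18} and Ou--Wang \cite{OW}, and combines it with \cite{BD}. Stronger results have appeared since. Gan, He, Li and Wu \cite{GHLW} proved Conjecture \ref{conj} for odd $n$ and $p\ge2+\frac8{3n-3}$, which gives the odd case of Theorem \ref{main} by interpolation. Their results in even dimensions were refined by Wang \cite{Wang1}. These papers combine refined decoupling with a two-ends reduction and, for $n\ge4$, with broad estimates. Finally, a preprint of OpenAI \cite{OpenAI}, explained in \cite{Wang2}, proves the whole conjecture. It constructs a conserved tensor in $3(n+1)$ variables and rests on the solution of a Dirichlet problem for a quaternionic Monge--Amp\`ere equation.

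Theorem \ref{main} is much weaker than the result of \cite{OpenAI}, and we show that it requires far less. We take for granted only Plancherel's theorem, non-stationary phase, Riesz--Thorin interpolation and the extension of real-valued Lipschitz functions. We do not treat the extension to other cones that is also given in \cite{GLMX}.

In place of the $k$-broad estimate we prove the $k$-linear restriction estimate for the cone in $\R^{n+1}$ at the exponent $2\frac{n+k+1}{n+k-1}$, with a loss of $R^\e$. Estimates of this strength are due to Wolff \cite{Wolff01} for $k=2$, Bennett--Carbery--Tao \cite{BCT} for $k=n+1$, Bejenaru \cite{Bej22} for $k=n$, and Temur \cite{Temur} for $k=n-1$. We know of no earlier proof for $3\le k\le n-2$.

Here is the idea. Let $u_1,\dots,u_k$ be waves of unit energy that travel in directions very close to $v_1,\dots,v_k$, and put $m=n+1-k$. By reading coordinates one digit at a time, we find in any finite set of lattice points a large subset $Y$, of cardinality $A_0A_1\cdots A_k$, which has two descriptions for each $i$.
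\begin{itemize}
\item It is a union of $A_i$ Lipschitz hypersurfaces transverse to $v_i$. Each of them receives a bounded amount of energy, so $\sum_Y|u_i|^2$ is essentially at most $A_i$.
\item It is a union of $A_0A_i$ Lipschitz graphs of dimension $k-1$. A wave emitted by one such graph has size $r^{-m/2}$ in $\ell^2$ on another at distance $r$. By $TT^*$, the sum $\sum_Y|u_i|^2$ is essentially at most $(A_0A_i)^{2/(m+2)}$.
\end{itemize}
A weighted geometric mean of the two bounds is $(A_0A_i^k)^{2/(n+k+1)}$. The geometric mean of this quantity over $i$ is $|Y|^{2/(n+k+1)}$, and that is the $k$-linear estimate. The same covering controls the narrow part of the wave, which is why decoupling is not needed.

Many of the ingredients come from earlier work. Coverings of finite planar sets by Lipschitz graphs are used by Alberti, Cs\"ornyei and Preiss \cite{ACP}, and pruning a tree to make it uniform is a standard device. Working with tiny caps and losing a constant at each scale is the method of Guth \cite{Guth15} and Bejenaru \cite{Bej17}; a similar iteration occurs in the fractal uncertainty principle \cite{BDy}. Lemma \ref{one}(b) is a form of the transverse equidistribution of \cite{Guth18}, the geometry of Lemma \ref{two} resembles that of \cite{Wolff01}, and Lemma \ref{many} follows Tomas \cite{Tomas}. The broad--narrow analysis is that of Bourgain--Guth \cite{BG} and Bourgain \cite{Bou}, with exponents balanced as in \cite{GLMX}. The use of wave envelopes to handle Lorentz rescaling comes from \cite{GWZ,GHLW}. What we believe to be new is the double covering and its combination with $TT^*$.

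Section \ref{s2} contains the basic reductions. Section \ref{s3} proves a trace inequality and Section \ref{s4} two geometric lemmas, from which the multilinear estimates are derived in Section \ref{s5}. Section \ref{s6} deals with rescaling, and Section \ref{s7} completes the proof.

\smallskip
{\bf Notation.} The symbols $O(\cdot)$ and $\sim$ hide constants that depend only on $n$. The symbols $O_\nu(\cdot)$ and $\lesssim_\nu$ hide constants that depend only on $n$ and $\nu$. The constant in $\lesssim$ may depend on all fixed parameters, such as $\e$, but never on the scales $R,r,\rho,s$ or on the functions and sets being estimated. We write $N_r(X)$ for the $r$-neighborhood of $X$, and $|X|$ for its cardinality or volume. Throughout, $0<\e<1/4$.

\section{Preliminaries}\label{s2}

\subsection{The cone}
Put $d=n+1$. For $x=(\bar x,t)$ and $\xi=(\bar\xi,\xi_d)$ in $\R^d$, let $\langle x,\xi\rangle=\bar x\cdot\bar\xi-t\xi_d$. Except in Section \ref{s3}, we take the Fourier transform on $\R^d$ with respect to this pairing, and we write $\spec F$ for the support of $\widehat F$. Then $\hw f$ has its spectrum on the cone $\xi_d=|\bar\xi|$, and the frequency $\xi$ travels in the direction $\xi$. We parametrize the cone by $\xi=\lambda\gamma(\omega)$, where $\omega\in\R^{n-1}$ and
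\begin{equation}\label{gamma}
\gamma(\omega)=(2\omega,\,1-|\omega|^2,\,1+|\omega|^2),\qquad \langle\gamma(\omega),\gamma(\omega')\rangle=-2|\omega-\omega'|^2.
\end{equation}
We also use $(\lambda,\omega)$ as coordinates for $\bar\xi$. Set $\Gamma(\Omega)=\{\lambda\gamma(\omega):\omega\in\Omega,\ 1\le\lambda\le2\}$. Let $\cD(s)$ be the family of dyadic cubes of side $s$ in $[0,1]^{n-1}$, and let $2\tau$ be the concentric double of a cube $\tau$.

\subsection{Local averages}
Let $w(x)=(1+|x|^2)^{-d}$, $w_r=r^{-d}w(\cdot/r)$ and $F^*=(|F|^2*w)^{1/2}$. The map $F\mapsto F^*$ is subadditive, and for $p\ge2$
\begin{equation}\label{star}
F^*(x)\lesssim(1+|x-x'|)^dF^*(x'),\qquad \int(|F|^2*w_r)^{p/2}\lesssim\|F\|_p^p.
\end{equation}
If $\spec F$ lies in a ball of radius $O(1)$, the reproducing formula gives $|F|\lesssim F^*$. In particular, the sum of $|F|^2$ over a fixed lattice is then $\lesssim\|F\|_2^2$.

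Fix a Schwartz function $\Psi$ with spectrum in the unit ball and with $|\Psi|\ge1$ on the unit ball. For $B=B(x_B,r)$ put $\Psi_B=\Psi((\cdot-x_B)/r)$. Suppose that the sets $N_{1/r}(\spec G_\tau)$ have overlap $O(1)$. Applying Plancherel's theorem to $\Psi_B\sum G_\tau$ and convolving in $x_B$ with $w_r$, we get
\begin{equation}\label{orth}
\Big|\sum_\tau G_\tau\Big|^2*w_r\lesssim\sum_\tau|G_\tau|^2*w_r.
\end{equation}

\subsection{Basic reductions}
From now on
\[
k=\Big\lfloor\frac n2\Big\rfloor+2,\qquad p=p_n=2\,\frac{n+k+1}{n+k-1},\qquad \beta=n\Big(\frac p2-1\Big)-1,\qquad\beta'=(k-3)\Big(\frac p2-1\Big).
\]
We have $3\le k\le n$ and $2k\le n+4$. Since $\frac p2-1=\frac2{n+k-1}$, it follows that
\begin{equation}\label{numerology}
p\le2\,\frac{k-1}{k-2},\qquad\beta'\le2\beta.
\end{equation}

Let $R$ be a large power of $4$. For $\theta\in\cD(R^{-1/2})$ let $\psi_\theta(\bar\xi)$ be the product of a fixed bump function of $\lambda$, supported in $[1,2]$, and a bump function of $\omega$ adapted to $2\theta$. We choose them so that $\sum_\theta\psi_\theta=1$ on a fixed open set. Let $\chi$ be a Schwartz function on $\R$ with spectrum in $[-1,1]$ and with $|\chi|\ge1$ on $[-1,1]$. Given $f$, define
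\begin{equation}\label{Ftheta}
F_\theta=\chi(t/R)\,\hw\psi_\theta(-i\nabla)f,\qquad F_\tau=\sum_{\theta\subset\tau}F_\theta,\qquad F=\sum_\theta F_\theta.
\end{equation}
Thus $\spec F_\theta\subset N_{1/R}(\Gamma(2\theta))$. We shall prove that
\begin{equation}\label{goal}
\|F\|_{L^p(\R^d)}^p\lesssim R^{\beta+1+\e}\|f\|_p^p.
\end{equation}

This implies Theorem \ref{main}. Indeed, let $\phi\in C_c^\infty(\R^n\setminus\{0\})$. A finite partition of unity, rotations and dilations turn \eqref{goal} into the case $q=p_n$ of
\begin{equation}\label{unit}
\|\hw\phi(-i\nabla)f\|_{L^q(\R^n\times[-R,R])}\lesssim R^{n(\frac12-\frac1q)+\e}\|f\|_q.
\end{equation}
For $|t|\le R$ the kernel $\mathcal K_t$ of this operator satisfies $\|\mathcal K_t\|_1\lesssim R^{n/2}\|(1+|\bar x|/R)^n\mathcal K_t\|_2\lesssim R^{n/2}$. So \eqref{unit} holds for $q=\infty$, and hence for all $q\ge p_n$. After reversing time and rescaling, the Littlewood--Paley piece of \eqref{LS} at frequency $N\ge1$ costs $N^{n(1/2-1/q)-1/q+\e}$ in $L^q$. These pieces can be summed, because
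\[
n\Big(\frac12-\frac1q\Big)-\frac1q=s_q-\Big(\frac2q-\frac12\Big).
\]
The low-frequency piece is a convolution with a kernel that is integrable uniformly in $t\in[1,2]$.

\section{A trace inequality}\label{s3}

A nonnegative function that is nearly constant in the vertical directions has about the same mass on a Lipschitz graph as on a horizontal plane. The next lemma makes this precise.

\begin{lemma}\label{trace}
Write $\R^d=\R^{d-\ell}\times\R^\ell$, with points $(z,y)$ and Euclidean dual variables $(\zeta,\eta)$. Let $0<\kappa<1/2$ and $\rho,C_1\ge1$. Let $S\subset\R^d$ be a $C_1^{-1}$-separated set, any two points of which satisfy $|y-y'|\le|z-z'|$. Suppose that $0\le H\in L^1(\R^d)$ and that
\[
|(\zeta,\eta)|\le C_1,\qquad|\eta|\le\kappa|(\zeta,\eta)|+C_1/\rho
\]
on the support of $\widehat H$. Then
\[
\sum_{x\in S}H(x)\le C(\kappa,C_1)\,\rho^{-\ell+O(1/\log(1/\kappa))}\int H.
\]
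\end{lemma}

\begin{proof}
Extending one coordinate at a time, we find $\Phi:\R^{d-\ell}\to\R^\ell$, with Lipschitz constant $O(1)$, whose graph contains $S$. Let $P_r(y)=c\,r(r^2+|y|^2)^{-(\ell+1)/2}$ be the Poisson kernel, and put
\[
U_r(z,y)=P_r(y-\Phi(z)),\qquad I(r)=\int HU_r.
\]
Since $\Phi$ is Lipschitz,
\begin{equation}\label{slow}
U_r(x+h)\le O(1)(1+|h|/r)^{\ell+1}U_r(x).
\end{equation}
Let $\varphi\ge0$ be an even Schwartz function on $\R^d$ with integral $1$ and spectrum in the unit ball, and let $\varphi_r=r^{-d}\varphi(\cdot/r)$. By \eqref{slow}, $\varphi_r*U_{r'}\sim U_{r'}$ whenever $r'\ge r$.

Suppose that $r\le\kappa\rho/C_1$. Then the nonnegative function $H*\varphi_r$ has its spectrum in $\{|\eta|\le2\kappa/r\}$. By the reproducing formula, it is at most $O(1)$ times its own convolution in $y$ with $P_{r/\kappa}$. As $P_r*P_{r/\kappa}=P_{r+r/\kappa}\le2P_{r/\kappa}$, we obtain
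\[
I(r)\sim\int(H*\varphi_r)U_r\le O(1)\int(H*\varphi_r)U_{r/\kappa}\sim I(r/\kappa).
\]
Starting from $r=1$, we reach a scale $r>\kappa\rho/C_1$ in at most $\log\rho/\log(1/\kappa)$ such steps. At that scale $I(r)\le O(r^{-\ell})\int H$.

It remains to bound the sum by $I(1)$. The reproducing formula gives $H\le C(C_1)\,H*(1+|\cdot|)^{-2d-2}$. For $x\in S$ we have $(1+|x-x'|)^{-\ell-1}\le O(U_1(x'))$ by \eqref{slow}, and $\sum_{x\in S}(1+|x-x'|)^{-d-1}\le C(C_1)$ by separation. Hence $\sum_SH\le C(C_1)I(1)$.
\end{proof}

\section{Two geometric lemmas}\label{s4}

We call points $\omega_1,\dots,\omega_j\in[0,1]^{n-1}$ \emph{$\nu$-transversal} if the vectors $v_i=\gamma(\omega_i)$ satisfy $|v_1\wedge\dots\wedge v_j|\ge\nu$. In this section and the next we fix such points, with $2\le j\le n$, and we put $m=d-j\ge1$. All constants are uniform in the choice of the points. We choose $\kappa$ small in terms of $n,\nu,\e$, then a large integer $M$ in terms of $n,\kappa,\e$, and finally we set
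\[
\delta=\kappa/M.
\]

Let $V$ be the span of the $v_i$, and let $W$ be its orthogonal complement for $\langle\cdot,\cdot\rangle$. By \eqref{gamma}, $\langle v_1+v_2,v_1+v_2\rangle=-4|\omega_1-\omega_2|^2$, and $|\omega_1-\omega_2|\gtrsim_\nu1$. So $V$ contains a uniformly timelike vector, and $W$ is uniformly spacelike. Choose a basis $e_1,\dots,e_m$ of $W$ that is orthonormal for $\langle\cdot,\cdot\rangle$. The matrix with columns $v_1,\dots,v_j,e_1,\dots,e_m$ and its inverse have norm $O_\nu(1)$. Let $\Lambda$ be the lattice generated by these vectors. Once an index $i$ is given, we write
\[
x=u\,v_i+\sum_{i'\ne i}z_{i'}v_{i'}+\sum_{l}y_le_l,
\]
and we regard $u$, $z$ and $y$ as linear functions of $x$. Note that $y_l(x)=\langle e_l,x\rangle$.

\subsection{Covering by Lipschitz graphs}

\begin{definition}
A set $S\subset\Lambda$ is an \emph{$i$-sheet} if every $h\in S-S$ satisfies $|u(h)|\le M|(z(h),y(h))|$. It is an \emph{$i$-strand} if every $h\in S-S$ satisfies
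\[
|u(h)|\le M|z(h)|\quad\text{and}\quad|y(h)|\le\kappa|z(h)|.
\]
\end{definition}

\begin{lemma}\label{cover}
Let $R\ge1$, and let $X\subset\Lambda$ be a nonempty set of diameter $O_\nu(R)$. There are a subset $Y\subset X$ and positive integers $A_0,\dots,A_j$ such that
\[
A_0A_1\cdots A_j=|Y|\gtrsim R^{-\e}|X|,\qquad A_0\lesssim R^m,
\]
and such that, for each $1\le i\le j$, the set $Y$ can be partitioned into $A_i$ $i$-sheets and also into $A_0A_i$ $i$-strands.
\end{lemma}

\begin{proof}
After a translation, the lattice coordinates of the points of $X$ lie in $[0,M^L)$, where $M^L\lesssim R$. Write them in base $M$, and list the $dL$ digits of a point in the following order. More significant places come first, and within each place the coordinates come in the order $e_1,\dots,e_m,v_1,\dots,v_j$. This makes $X$ the set of leaves of a tree of depth $dL$, in which each vertex has at most $M$ children.

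We prune the tree twice. Let $J=\lceil\sqrt d/\kappa\rceil+1$. First keep a fraction at least $J^{-dL}$ of the points, so that each of the $dL$ digits lies in a fixed residue class modulo $J$. Then go through the depths from the leaves to the root. At each depth, sort the vertices by the dyadic size of their number of children, keep the class that carries the most leaves, and delete at most half of the children of each vertex to make these numbers equal. The subtrees below have already been equalized, so this keeps a fraction at least $(2\log_2 2M)^{-1}$ of the leaves. If $M$ is large, the remaining set $Y$ satisfies
\[
|Y|\ge(2J\log_2 2M)^{-dL}|X|\ge M^{-\e L}|X|.
\]
In its tree, the number of children of a vertex depends only on the depth. Let $A_i$ be the product of these numbers over the digits of the $v_i$-coordinate, and let $A_0$ be their product over the digits of $y$. Then $|Y|=A_0\cdots A_j$ and $A_0\le M^{mL}\lesssim R^m$.

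Number the children of each vertex $1,2,\dots$, and label each digit of a point by the number of the corresponding child. Fix $i$, and group the points of $Y$ by the labels of the digits of $u$. There are $A_i$ groups. Let $h$ be the difference of two distinct points in one group, and suppose that the first digit in which they differ is in the place $M^l$. This digit does not belong to $u$, because a child is determined by its parent and its number. By the congruence condition, $|(z(h),y(h))|\ge(J-1)M^l$, whereas $|u(h)|<M^{l+1}$. So each group is a sheet.

Next, group the points by the labels of the digits of both $u$ and $y$. There are $A_0A_i$ groups. The first digit in which two points of a group differ now belongs to $z$, so $|z(h)|\ge(J-1)M^l$. The digits of $y$ in the place $M^l$ precede it, and therefore agree. Hence $|y(h)|\le\sqrt d\,M^l\le\kappa|z(h)|$, and each group is a strand.
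\end{proof}

\subsection{Light rays that meet a strand}
Let $\Gamma_i=\Gamma(B(\omega_i,\delta))$, and let
\[
\Gamma_i^+=\{\lambda\gamma(\omega):|\omega-\omega_i|\le2\delta,\ 1/2\le\lambda\le3\}.
\]
Every $\xi\in\Gamma_i^+$ has the form $\lambda v_i+O(\delta)$, so $|z(\xi)|+|y(\xi)|\lesssim_\nu\delta$. The next lemma says that the directions in which one sees a strand from a distant point form a Lipschitz graph with small constant.

\begin{lemma}\label{rays}
Let $S$ be an $i$-strand, let $x_0\in\R^d$ and $1\le\rho\le r$. Suppose that $x_1,x_2\in S$ satisfy
\[
x_l=x_0+t_l\xi_l+O(\rho),\qquad\xi_l\in\Gamma_i^+,\quad|t_l|\sim r\qquad(l=1,2).
\]
Then
\[
|x_1-x_2|\lesssim_\nu M(r|\xi_1-\xi_2|+\rho),\qquad|y(\xi_1-\xi_2)|\lesssim_\nu\kappa|\xi_1-\xi_2|+\rho/r.
\]
\end{lemma}

\begin{proof}
Put $h=x_1-x_2$ and $\Delta=r|\xi_1-\xi_2|+\rho$. We have $|h|\lesssim_\nu M|z(h)|$ and
\begin{equation}\label{hdec}
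h=t_1(\xi_1-\xi_2)+(t_1-t_2)\xi_2+O(\rho).
\end{equation}
Thus $|t_1-t_2|\lesssim_\nu M|z(h)|+\Delta$. The $z$-component of \eqref{hdec} gives
\[
|z(h)|\lesssim_\nu\Delta+\delta|t_1-t_2|\lesssim_\nu\Delta+\kappa|z(h)|.
\]
Since $\kappa$ is small, $|z(h)|\lesssim_\nu\Delta$. This proves the first assertion, and shows that $\delta|t_1-t_2|\lesssim_\nu\kappa\Delta$. The $y$-component of \eqref{hdec} now gives
\[
r|y(\xi_1-\xi_2)|\lesssim_\nu|y(h)|+\delta|t_1-t_2|+\rho\lesssim_\nu\kappa\Delta+\rho.\qedhere
\]
\end{proof}

\section{Multilinear estimates}\label{s5}

Part (a) of the following theorem will control the broad part of a wave, and part (b) the narrow part. Part (b) is a variant of the theorem of \cite{BCT}, but here it costs only three more lines.

\begin{theorem}\label{multi}
Let $2\le j\le n$ and $\nu,\e>0$. There is $\delta>0$ with the following property. Let $\omega_1,\dots,\omega_j$ be $\nu$-transversal, and define $V$ and $\Gamma_i$ as above. Let $B=B(x_B,R)$ with $R\ge1$, and let $F_i\in L^2(\R^d)$ satisfy $\spec F_i\subset N_{O(1/R)}(\Gamma_i)$.
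\begin{itemize}
\item[(a)] If $q=2\frac{n+j+1}{n+j-1}$, then
\[
\int_B\prod_{i=1}^j(F_i^*)^{q/j}\lesssim R^{nq/2+\e}\prod_{i=1}^j\big(|F_i|^2*w_R(x_B)\big)^{q/(2j)}.
\]
\item[(b)] If also $\spec F_i\subset N_{O(1/R)}(V)$ for all $i$, and $2\le q\le\frac{2j}{j-1}$, then the same inequality holds with $R^{d+\e}$ in place of $R^{nq/2+\e}$.
\end{itemize}
\end{theorem}

\begin{remark}
If $u_i=\hw f_i$ has its spectrum in $\Gamma_i$, then (a), applied to $F_i=\chi(t/R)u_i$, gives the multilinear restriction estimate mentioned in the introduction:
\[
\Big\|\prod_i|u_i|^{1/j}\Big\|_{L^q(B(0,R))}\lesssim R^\e\prod_i\|f_i\|_2^{1/j}.
\]
Wider transversal sectors are handled by cutting them into sectors of width $\delta$.
\end{remark}

In the next three subsections the index $i$ is fixed, and we speak simply of sheets and strands.

\subsection{One sheet or strand}
We call $\Sigma\subset\Gamma_i^+$ \emph{$\rho$-flat} if
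\[
|y(\xi-\xi')|\lesssim_\nu\kappa|\xi-\xi'|+1/\rho\qquad(\xi,\xi'\in\Sigma).
\]

\begin{lemma}\label{one}
Let $\Sigma\subset\Gamma_i^+$, $\rho\ge1$ and $\spec G\subset N_{O(1/\rho)}(\Sigma)$.
\begin{itemize}
\item[(a)] If $S$ is a sheet, then $\sum_S|G|^2\lesssim\rho^{-1+\e}\|G\|_2^2$.
\item[(b)] If $S$ is a strand and $\Sigma$ is $\rho$-flat, then $\sum_S|G|^2\lesssim\rho^{-1-m+\e}\|G\|_2^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\xi,\xi'\in\Gamma_i^+$ we have $\langle\xi+\xi',\xi-\xi'\rangle=0$ and $\xi+\xi'=(\lambda+\lambda')v_i+O(\delta)$. Hence
\begin{equation}\label{cone}
M|\langle v_i,\xi-\xi'\rangle|\le O(\kappa)|\xi-\xi'|.
\end{equation}
We apply Lemma \ref{trace} to $H=|G|^2$, whose spectrum lies in $N_{O(1/\rho)}(\Sigma-\Sigma)$, in the linear coordinates $(z,u/2M,y)$. The variables dual to $u/2M$ and $y$ are $2M\langle v_i,\xi\rangle$ and $y(\xi)$, and $|\xi|$ is at most $O_\nu(1)$ times the length of the whole dual vector. In (a) the vertical variable is $u/2M$, so $\ell=1$. In (b) it is $(u/2M,y)$, so $\ell=m+1$. By \eqref{cone}, and by flatness in case (b), the hypotheses hold with $O_\nu(\kappa)$ in place of $\kappa$ and with $C_1\lesssim1$. For small $\kappa$ the loss in the exponent is at most $\e$.
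\end{proof}

\subsection{Two strands}
Let $\mu$ be the measure $d\bar\xi$ on the cone, multiplied by a smooth cutoff with values in $[0,1]$ that is supported in $\Gamma_i^+$ and equals $1$ near $\Gamma_i$. For $g\in L^2(\mu)$ and finitely supported $a:\Lambda\to\mathbb C$, put
\[
Eg(x)=\int e^{i\langle x,\xi\rangle}g(\xi)\,d\mu(\xi),\qquad E^*a(\xi)=\sum_xa(x)e^{-i\langle x,\xi\rangle}.
\]
Plancherel's theorem at each fixed time shows that, for a ball $B$ of radius $r$,
\begin{equation}\label{energy}
\|\Psi_BEg\|_2^2\lesssim r\|g\|_{L^2(\mu)}^2.
\end{equation}

\begin{lemma}\label{two}
Let $S,S'$ be strands such that $|x-x'|\sim r\ge1$ for all $x\in S$ and $x'\in S'$. If $a$ is supported in $S$ and $b$ in $S'$, then
\[
\Big|\int E^*a\,\overline{E^*b}\,d\mu\Big|\lesssim r^{-m/2+O(\e)}\|a\|_{\ell^2}\|b\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Put $\rho=r^{1/2+\e}$. Write $a=\sum a_Q$ and $b=\sum b_{Q'}$ according to a grid of cubes of side $\rho$. Write $\mu=\sum\mu_\vartheta$ by a smooth partition of unity at scale $\rho/r$, where $\vartheta$ denotes the support of $\mu_\vartheta$. Call the triple $(Q,Q',\vartheta)$ \emph{linked} if $\dist(x'-x,\R\xi)\le\rho$ for some $x\in S\cap Q$, $x'\in S'\cap Q'$ and $\xi\in\vartheta$.

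The gradient in $\bar\xi$ of the phase $\langle x'-x,\xi\rangle$ has length at least $\dist(x'-x,\R\xi)$, and its higher derivatives are $\lesssim r$. For a triple that is not linked, each integration by parts in $\int e^{i\langle x'-x,\xi\rangle}d\mu_\vartheta$ therefore gains a factor $r/\rho^2=r^{-2\e}$. Such triples contribute $\lesssim r^{-d}\|a\|_{\ell^2}\|b\|_{\ell^2}$ in total.

Fix $Q$, with center $x_0$. If $(Q,Q',\vartheta)$ is linked, there is $x'\in S'\cap Q'$ such that $x'=x_0+t'\xi+O(\rho)$ for every $\xi\in\vartheta$, where $|t'|\sim r$. Lemma \ref{rays} has two consequences. For each $\vartheta$, the number of cubes $Q'$ linked with $Q$ and $\vartheta$ is $\lesssim1$. Also, the union $\Sigma_Q$ of all the $\vartheta$ that occur in a linked triple with $Q$ is $(r/\rho)$-flat. The same holds with the roles of $Q$ and $Q'$ exchanged. By the Cauchy--Schwarz inequality, the linked triples contribute
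\begin{equation}\label{CS}
\lesssim\Big(\sum_Q\int_{\Sigma_Q}|E^*a_Q|^2d\mu\Big)^{1/2}\Big(\sum_{Q'}\int_{\Sigma_{Q'}}|E^*b_{Q'}|^2d\mu\Big)^{1/2}.
\end{equation}
Let $g$ be supported in $\Sigma_Q$, and let $B\supset Q$ be a ball of radius $\sim\rho$. The spectrum of $\Psi_BEg$ lies in $N_{O(\rho/r)}(\Sigma_Q)$. By Lemma \ref{one}(b) and \eqref{energy},
\[
\sum_{S\cap Q}|Eg|^2\lesssim(r/\rho)^{-1-m+\e}\rho\,\|g\|_{L^2(\mu)}^2\le r^{-m/2+O(\e)}\|g\|_{L^2(\mu)}^2.
\]
By duality, $\int_{\Sigma_Q}|E^*a_Q|^2d\mu\lesssim r^{-m/2+O(\e)}\|a_Q\|_{\ell^2}^2$, and similarly for $b_{Q'}$. Insert these bounds in \eqref{CS}.
\end{proof}

\subsection{Many strands}

\begin{lemma}\label{many}
Let $Y$ be a disjoint union of $T$ strands, of diameter $O_\nu(R)$. If $\spec G\subset N_{O(1/R)}(\Gamma_i)$, then
\[
\sum_Y|G|^2\lesssim R^{-1+O(\e)}\,T^{2/(m+2)}\|G\|_2^2.
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large. Slicing $\widehat G$ along translates of the cone gives $G=\int e^{-ith}Eg_h\,dh$, where $h$ ranges over an interval of length $O(1/R)$ and $\int\|g_h\|_{L^2(\mu)}^2dh\lesssim\|G\|_2^2$. By the inequalities of Minkowski and Cauchy--Schwarz and by duality, it suffices to prove that
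\begin{equation}\label{TT}
\int|E^*a|^2d\mu\lesssim R^{O(\e)}\,T^{2/(m+2)}\|a\|_{\ell^2}^2
\end{equation}
for $a$ supported in $Y$.

Take a dyadic number $r_0\sim T^{2/(m+2)}$, and use the Whitney decomposition of $Y\times Y$, stopped at scale $r_0$. This writes the left side of \eqref{TT} as a sum of terms $\int E^*a_Q\overline{E^*a_{Q'}}\,d\mu$, where $Q,Q'$ are dyadic cubes of the same side $r$ and $a_Q$ is the restriction of $a$ to $Q$. Either $r=r_0$ and the cubes are equal or adjacent, or $r_0\le r\lesssim R$ and $\dist(Q,Q')\sim r$. Each cube is paired with $O(1)$ others.

A term of the first kind is $\lesssim r_0\|a_Q\|_{\ell^2}\|a_{Q'}\|_{\ell^2}$, by the dual form of \eqref{energy}. In a term of the second kind, split $a_Q$ and $a_{Q'}$ among the $T$ strands. Lemma \ref{two} and the Cauchy--Schwarz inequality bound it by a constant times $Tr^{-m/2+O(\e)}\|a_Q\|_{\ell^2}\|a_{Q'}\|_{\ell^2}$. Since $m\ge1$, the total is $\lesssim(r_0+R^{O(\e)}Tr_0^{-m/2})\|a\|_{\ell^2}^2$, which is \eqref{TT}.
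\end{proof}

\subsection{Proof of Theorem \ref{multi}}
Normalize so that $|F_i|^2*w_R(x_B)=1$, and put $\Pi=\prod_i(F_i^*)^{1/j}$. By \eqref{star}, $\int_B\Pi^q\lesssim\sum_{\Lambda\cap B'}\Pi^q$, where $B'$ is a concentric ball of radius $O_\nu(R)$. Let $X\subset\Lambda\cap B'$ be nonempty, and let $\alpha=\min_X\Pi$. It suffices to show that
\begin{equation}\label{weak}
\alpha^q|X|\lesssim R^{nq/2+O(\e)}\ \text{ in case (a)},\qquad\alpha^q|X|\lesssim R^{d+O(\e)}\ \text{ in case (b)}.
\end{equation}
Indeed, let $X$ consist of the $N$ points where $\Pi$ is largest, and sum over $N\lesssim R^d$. This loses only a factor $\log2R$, and we then rename $\e$.

Take $Y,A_0,\dots,A_j$ from Lemma \ref{cover}. Suppose that $\sum_Y|G|^2\lesssim\Theta_i\|G\|_2^2$ for all $G$ with spectrum in $N_{1/R}(\spec F_i)$. Apply this to $G=\Psi_{B'}F_i(\cdot-h)$ and integrate against $w(h)$. As $w*w_R\lesssim w_R$, we get $\sum_Y(F_i^*)^2\lesssim R^d\Theta_i$. By H\"older's inequality,
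\begin{equation}\label{holder}
\alpha^2|Y|\lesssim R^d\prod_i\Theta_i^{1/j}.
\end{equation}

In case (a), Lemma \ref{one}(a) and Lemma \ref{many} allow us to take
\[
\Theta_i=R^{-1+O(\e)}\min\big\{A_i,\,(A_0A_i)^{2/(m+2)}\big\}\le R^{-1+O(\e)}(A_0A_i^j)^{2/(d+j)}.
\]
Here we bounded the minimum by the geometric mean with weights proportional to $j-1$ and $1+m/2$, whose sum is $(d+j)/2$. So \eqref{holder} becomes $\alpha^2|Y|\lesssim R^{n+O(\e)}|Y|^{2/(d+j)}$. Since $1-\frac2{d+j}=\frac2q$ and $|X|\lesssim R^\e|Y|$, this gives \eqref{weak}.

In case (b), the set $\Gamma_i\cap N_{O(1/R)}(V)$ is $R$-flat, so Lemma \ref{one}(b) allows $\Theta_i=R^{-1-m+\e}A_0A_i$. Since $A_0\lesssim R^m$,
\[
\prod_i\Theta_i^{1/j}=R^{-1-m+\e}A_0^{1-1/j}|Y|^{1/j}\lesssim R^\e(|Y|/R^d)^{1/j}.
\]
So $\alpha^2(|Y|/R^d)^{1-1/j}\lesssim R^\e$ by \eqref{holder}. This gives \eqref{weak}, because $|Y|\lesssim R^d$ and $\frac2q\ge1-\frac1j$. \qed

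\section{Lorentz rescaling}\label{s6}

Let $\tau=c+s[0,1]^{n-1}\in\cD(s)$. The components of $\gamma$ form a basis for the span of $1,\omega_1,\dots,\omega_{n-1},|\omega|^2$. Hence there is a linear map $L_\tau$ of $\R^d$ with
\[
L_\tau\gamma(\omega)=\gamma(c+s\omega),\qquad\|L_\tau^{-1}\|=O(s^{-2}).
\]
By \eqref{gamma}, $\langle L_\tau x,L_\tau x'\rangle=s^2\langle x,x'\rangle$, and so $|\det L_\tau|=s^d$. Let $F_\theta$ be as in \eqref{Ftheta}, with $\theta\subset\tau$. The function $\widetilde F_\theta(x)=F_\theta(s^{-2}L_\tau x)$ has spectrum $L_\tau^{-1}\spec F_\theta$, so
\begin{equation}\label{rescale}
\spec\widetilde F_\theta\subset N_{O(1/\widetilde R)}(\Gamma(2\widetilde\theta)),\qquad\widetilde R=Rs^2,\quad\widetilde\theta=(\theta-c)/s\in\cD(\widetilde R^{-1/2}).
\end{equation}
Moreover $\sum_{\theta\subset\tau}|\widetilde F_\theta|^2*w_{\widetilde R}(x)=\cE_\tau(s^{-2}L_\tau x)$, where
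\[
\cE_\tau(x)=\sum_{\theta\subset\tau}\int|F_\theta(x-RL_\tau h)|^2w(h)\,dh.
\]
The rescaling does not preserve the plane $t=0$. We therefore compare $\cE_\tau$ with $f$ in the original coordinates, where the comparison is finite speed of propagation.

\begin{lemma}\label{envelope}
For dyadic $R^{-1/2}\le s\le1$ we have $\sum_{\tau\in\cD(s)}\int\cE_\tau^{p/2}\lesssim R\|f\|_p^p$.
\end{lemma}

\begin{proof}
The quantity $\cE_\tau(x)^{1/2}$ is the Hilbert space norm of a linear function of $f$. By interpolation it suffices to prove the lemma with $2$ in place of $p$, which is Plancherel's theorem, and to show that $\cE_\tau\lesssim\|f\|_\infty^2$.

Let $e\in S^{n-1}$ be such that $\gamma(c)$ is parallel to $(e,1)$. Let $D$ be the linear map of $\R^n$ that dilates by $Rs^2$ along $e$ and by $Rs$ on $e^\perp$. Then $|\det RL_\tau|=R\det D$, and
\[
|D^{-1}(\bar x-te)|\lesssim|h|\qquad\text{when }(\bar x,t)=RL_\tau h.
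\]
By linearity it is enough to check this for $h=\gamma(\omega)$ with $\omega\in[0,1]^{n-1}$. In that case $\bar x-te=t(e'-e)$, where $t\sim R$ and $e'$ is a unit vector within $O(s)$ of $e$.

Fix a point $(\bar x_0,t_0)$. Put $b=\bar x_0-t_0e$ and $g(y)=f(b+Dy)$. The substitution $\bar x=b+te+Dy$ gives
\begin{equation}\label{env}
\cE_\tau(\bar x_0,t_0)\lesssim\frac1R\int|\chi(t/R)|^2\sum_{\theta\subset\tau}\int_{\R^n}\frac{|\mathfrak m_{\theta,t}(-i\nabla)g(y)|^2}{(1+|y|^2)^{d}}\,dy\,dt,
\end{equation}
where $\mathfrak m_{\theta,t}(\eta)=\psi_\theta(\bar\xi)\exp(-it(|\bar\xi|-e\cdot\bar\xi))$ and $\bar\xi=D^{-1}\eta$.

The vector $\zeta=\eta/(Rs^2)$ is obtained from $\bar\xi$ by dividing its component in $e^\perp$ by $s$. On the supports of these multipliers, the functions $\lambda$, $(\omega-c)/s$ and $s^{-2}(|\bar\xi|-e\cdot\bar\xi)$ have bounded derivatives of all orders in $\zeta$. Each $\zeta$-derivative of $\mathfrak m_{\theta,t}$ therefore costs at most $R^{1/2}s+|t|s^2\le(1+|t|/R)Rs^2$. Since the supports have bounded overlap,
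\[
\sum_\theta|\partial_\eta^\alpha\mathfrak m_{\theta,t}|^2\lesssim(1+|t|/R)^{2d}\qquad(|\alpha|\le d).
\]
By the Leibniz rule and duality, multiplication by $(\mathfrak m_{\theta,t})_\theta$ maps the Sobolev space $H^{-d}$ to $\ell^2(H^{-d})$ with norm $\lesssim(1+|t|/R)^d$. Thus the sum over $\theta$ in \eqref{env} is
\[
\lesssim(1+|t|/R)^{2d}\int|g|^2(1+|y|^2)^{-d}dy\lesssim(1+|t|/R)^{2d}\|f\|_\infty^2.
\]
Integration in $t$ finishes the proof.
\end{proof}

\section{Proof of the main theorem}\label{s7}

We bound a wave by a broad term, to which Theorem \ref{multi}(a) applies, and by narrow terms, which involve smaller sectors and can be rescaled. The following proposition is one step of this process.

\begin{proposition}\label{step}
For each $\e>0$ there are constants $C,R_0$ and powers of two $K_2,\dots,K_k\in[2,R_0^{1/2}]$ with the following property. Let $R\ge1$ be a power of $4$. For $\theta\in\cD(R^{-1/2})$ let $F_\theta\in L^2(\R^d)$ have spectrum in $N_{O(1/R)}(\Gamma(2\theta))$, and define $F_\tau$ and $F$ as the sums in \eqref{Ftheta}. Then
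\[
\|F\|_p^p\le CR^{\beta+\e}\int\Big(\sum_\theta|F_\theta|^2*w_R\Big)^{p/2}+\frac1k\sum_{j=2}^kK_j^{\beta'+2\e}\sum_{\tau\in\cD(1/K_j)}\|F_\tau\|_p^p,
\]
where the second term is omitted if $R<R_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_\theta$ be as in \eqref{Ftheta}, and put $\mathcal N(s)=\sum_{\tau\in\cD(s)}\|F_\tau\|_p^p$. For each $\tau\in\cD(s)$ apply Proposition \ref{step} to the functions \eqref{rescale}, and undo the change of variables. The Jacobians cancel. Summing in $\tau$ and using Lemma \ref{envelope}, we find
\[
\mathcal N(s)\le C'(Rs^2)^{\beta+\e}R\|f\|_p^p+\frac1k\sum_{j=2}^kK_j^{\beta'+2\e}\mathcal N(s/K_j),
\]
with no second term when $Rs^2<R_0$. By \eqref{numerology}, $K_j^{\beta'+2\e}K_j^{-2(\beta+\e)}\le1$. Induction on $s$, starting from $s=R^{-1/2}$, therefore gives
\[
\mathcal N(s)\le kC'(Rs^2)^{\beta+\e}R\|f\|_p^p.
\]
The case $s=1$ is \eqref{goal}.
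\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
For bounded $R$ the first term suffices, since $|F|\lesssim F^*$. So let $R$ be large in terms of all the parameters below.

\emph{Parameters.} Put $\delta_1=\nu_1=1$. For $j=2,\dots,k$ in turn, choose a large power of two $K_j\ge1/\delta_{j-1}$, set $\nu_j=\nu_{j-1}/(2K_j)$, and choose a dyadic $\delta_j\le1/K_j$ with two properties. First, for $\alpha\in\cD(\delta_j)$ the diameter of $2\alpha$ is at most the number $\delta$ that Theorem \ref{multi} provides for $j$, $\nu_j/2$ and $\e$. Second, $\nu_j$-transversal points remain $\nu_j/2$-transversal when each of them moves within a cube of $\cD(\delta_j)$. We write $C_j$ for constants that depend only on $n$, $\e$ and the parameters with index at most $j$.

Call a $j$-tuple of cubes in $\cD(\delta_j)$ \emph{transversal} if their centers are $\nu_j$-transversal. Put
\[
b_j=\max_{(\alpha_1,\dots,\alpha_j)\text{ transversal}}\ \min_iF_{\alpha_i}^*.
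\]
Then $|F|\lesssim F^*=b_1$. Apply Theorem \ref{multi}(a) and \eqref{orth} to each transversal $k$-tuple on the ball $B(x_0,R)$, and integrate in $x_0$. Since $np/2-d=\beta$, we get
\begin{equation}\label{broad}
\|b_k\|_p^p\le C_kR^{\beta+\e}\int\Big(\sum_\theta|F_\theta|^2*w_R\Big)^{p/2}.
\end{equation}
We claim that for $1\le j<k$, with $K=K_{j+1}$,
\begin{equation}\label{narrow}
\|b_j\|_p^p\le C_{j+1}\|b_{j+1}\|_p^p+C_jK^{\beta'+\e}\sum_{\tau\in\cD(1/K)}\|F_\tau\|_p^p.
\end{equation}
When these inequalities are chained together, the last sum acquires the coefficient $C_jK^{\beta'+\e}$, with a new $C_j$. We choose $K$ so large that $K^\e\ge kC_j$. Then \eqref{broad} and \eqref{narrow} give the proposition.

\emph{Proof of \eqref{narrow}.} The number of transversal $j$-tuples is at most $C_j$, so we may fix one, $(\alpha_1,\dots,\alpha_j)$. Fix also a ball $B=B(x_0,K)$. Among the cubes of $\cD(\delta_{j+1})$ in $\alpha_i$, let $\alpha_i'$ maximize $F^*_{\alpha_i'}(x_0)$, and let $\omega_i$ be its center. The $\omega_i$ are $\nu_j/2$-transversal. Let $V$ be the span of the $\gamma(\omega_i)$. Let $\cT$ be the set of $\tau\in\cD(1/K)$ that contain a point $\omega$ with $\dist(\gamma(\omega),V)<1/K$, and put
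\[
G_i=\sum_{\tau\in\cT,\ \tau\subset\alpha_i}F_\tau.
\]
Then
\begin{equation}\label{dich}
\min_iF^*_{\alpha_i}\le C_{j+1}b_{j+1}(x_0)+\min_iG_i^*\qquad\text{on }B.
\end{equation}
Indeed, if $F^*_{\alpha_i'}(x_0)\le b_{j+1}(x_0)$ for some $i$, this follows from the choice of $\alpha_i'$, subadditivity and \eqref{star}. Otherwise, let $\alpha'\in\cD(\delta_{j+1})$ lie in a cube of $\cD(1/K)\setminus\cT$. The tuple $(\alpha_1',\dots,\alpha_j',\alpha')$ is transversal by the choice of $\nu_{j+1}$, so $F^*_{\alpha'}(x_0)\le b_{j+1}(x_0)$. Each $F_{\alpha_i}-G_i$ is a sum of such functions $F_{\alpha'}$, and \eqref{dich} follows as before.

If $j=1$, then $|\cT|=O(1)$, and so
\begin{equation}\label{n1}
\frac1{|B|}\int_B(G_1^*)^p\le\frac{C_1}{|B|}\sum_{\tau\in\cD(1/K)}\int_B(F_\tau^*)^p.
\end{equation}
If $j\ge2$, then $V$ contains a uniformly timelike vector, as in Section \ref{s4}. A Lorentz transformation of norm at most $C_j$ takes $V$ to a coordinate subspace that contains the time axis. It takes the directions of the cubes in $\cT$ into the $C_j/K$-neighborhood of a great sphere $S^{j-2}\subset S^{n-1}$. Hence $|\cT|\le C_jK^{j-2}\le C_jK^{k-3}$. The spectra of the $G_i$ lie within $O(1/K)$ of $V$, and $p\le\frac{2j}{j-1}$ by \eqref{numerology}. So Theorem \ref{multi}(b) applies at scale $K$. Together with \eqref{orth} and H\"older's inequality, it gives
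\begin{equation}\label{n2}
\begin{aligned}
\frac1{|B|}\int_B\min_i(G_i^*)^p&\le C_jK^\e\Big(\sum_{\tau\in\cT}|F_\tau|^2*w_K(x_0)\Big)^{p/2}\\
&\le C_jK^{\beta'+\e}\sum_{\tau\in\cD(1/K)}\big(|F_\tau|^2*w_K(x_0)\big)^{p/2}.
\end{aligned}
\end{equation}
Average the $p$-th power of \eqref{dich} over $B$, use \eqref{n1} or \eqref{n2}, and integrate in $x_0$. By the second inequality in \eqref{star}, the result is \eqref{narrow}.
\end{proof}

\end{document}
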